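\documentclass[12pt,oneside]{amsart}
\usepackage{amssymb,amsmath,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem*{example}{Example}
\numberwithin{equation}{section}
\newcommand{\T}{\mathcal T}
\newcommand{\B}{\mathcal B}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\Hr}{H^{\mathrm{rel}}}
\newcommand{\Ho}{H^{\mathrm{op}}}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fn}{\mathfrak n}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}

\title[No three-dimensional slice]{Teichm\"uller spaces and bounded symmetric domains share no three-dimensional slice}
\author{Claude}
\date{Autonomous unpublished manuscript}

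\begin{document}

\begin{abstract}
A real normed space that embeds isometrically in a tangent space of Teichm\"uller space and in a tangent space of a bounded symmetric domain has dimension at most two. In particular, the Teichm\"uller norm has no round slice of complex dimension two, which answers two questions of Antonakoudis.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Antonakoudis~\cite{A1} proved that a Teichm\"uller space $\T_{g,n}$ and a bounded symmetric domain $\B$, both of complex dimension at least two, admit no holomorphic isometric immersions into one another for their Kobayashi metrics. We show that the obstruction is already present in a single tangent space, and in each of its subspaces of real dimension three. By a \emph{slice} of a tangent space we mean a real-linear subspace, equipped with the Kobayashi norm.

\begin{thm}\label{main}
Let $X\in\T_{g,n}$ and let $p$ be a point of a bounded symmetric domain $\B$. If a slice $V\subset T_X\T_{g,n}$ is isometric, by a real-linear map, to a slice of $T_p\B$, then
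\[\dim_\R V\le 2.\]
\end{thm}

The bound is optimal, since every complex line attains it. The proof uses the transcendence of periods, together with holomorphic two-forms on a threefold.

The theorem of~\cite{A1} is the case where $V$ is given by the derivative of a holomorphic isometric immersion. Taking $\B$ to be a ball, we also obtain negative answers to both questions posed there.

\begin{cor}
No slice of $T_X\T_{g,n}$ of real dimension three or more is Euclidean. In particular:
\begin{enumerate}
\item there is no round slice of complex dimension two;
\item a map to $\T_{g,n}$ from a Hermitian manifold of complex dimension at least two, or from a Riemannian manifold of dimension at least three, cannot have an isometric derivative at any point.
\end{enumerate}
\end{cor}

The next consequence is local and makes no regularity assumption on the map.

\begin{cor}
Let $M$ be a $C^1$ submanifold of real dimension at least three in one of the spaces $\T_{g,n}$, $\B$. No map from $M$ to the other space multiplies all ambient Kobayashi distances by a constant $c>0$.
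\end{cor}
\begin{proof}
Such a map is locally Lipschitz, so it is differentiable somewhere by Rademacher's theorem. Both distances come from continuous Finsler norms, so the derivative multiplies norms by $c$. This contradicts Theorem~\ref{main}.
\end{proof}

Call a slice \emph{semialgebraic} if its unit ball is a semialgebraic set. We deduce Theorem~\ref{main} from the following result.

\begin{thm}\label{semi}
Let $V\subset T_X\T_{g,n}$ be a semialgebraic slice.
\begin{enumerate}
\item If $\dim_\R V\ge3$, then $V+iV$ has complex dimension two, and there are linearly independent $u_0,u_1\in V$ such that
\[\|u_0+\tau u_1\|=1+o(\tau^2)\quad\text{as }\tau\to0\text{ in }\R.\]
\item If $g=0$ and $\dim_\R V\ge2$, then $V$ is a complex line.
\end{enumerate}
\end{thm}

Case (1) does occur: in \S\ref{sec:slices} we exhibit a semialgebraic complex plane tangent to $\T_{1,3}$.

\subsection*{Questions} Our arguments leave two points undecided.

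\noindent\textbf{1.} When $g\ge1$, is every Euclidean slice of real dimension two a complex line?

\noindent\textbf{2.} Is every semialgebraic complex plane isometric to the one in \S\ref{sec:slices}?

\subsection*{Notes and References}
The equality of the Teichm\"uller and Kobayashi metrics is due to Royden~\cite{Roy}. So is the idea of reading the zeros of quadratic differentials from the shape of the unit sphere, which we use in \S\ref{sec:slices}.

The closest earlier results are those of Antonakoudis. He excluded holomorphic isometric immersions of complete K\"ahler manifolds of dimension at least two and holomorphic curvature at least $-4$~\cite{A1}. He showed that totally geodesic isometric disks are holomorphic or anti-holomorphic~\cite{A2}. He also showed that the \emph{cotangent} space contains no round complex plane~\cite[Theorem 8.1]{A3}. A slice of the tangent space is dual to a quotient of the cotangent space, so that result does not apply to it.

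Markovic~\cite{Mar} found a different obstruction to holomorphic isometries $\T_g\to\B$, namely that the Carath\'eodory and Kobayashi metrics of $\T_g$ differ; see also~\cite{GM}. For the rigidity of holomorphic isometries between Teichm\"uller spaces, and of totally geodesic complex submanifolds, see~\cite{BS,Jia}.

Our main tool is the Ax--Schanuel theorem of~\cite{BCFN,BT}. Functional transcendence was applied to strata of differentials in~\cite{KL,BT}, and algebraicity was used to rule out common K\"ahler submanifolds in~\cite{HY}. The genus zero case of \S\ref{sec:forms} is a variant of Pirola's rigidity theorem for hyperelliptic curves in abelian varieties~\cite{Pir}.

\section{Preliminaries}

We may assume $3g-3+n\ge2$. We regard $X$ as a compact Riemann surface with a set $D$ of $n$ marked points. It stays fixed throughout.

\subsection*{Quadratic differentials}
Let $Q=H^0(X,K_X^2(D))$, with norm $\|q\|=\int_X|q|$. The tangent space $T=T_X\T_{g,n}$ is the dual normed space. For $q\neq0$ define $v(q)\in T$ by
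\[\ip{\varphi}{v(q)}=\int_X\varphi\,\frac{\bar q}{|q|},\qquad\varphi\in Q.\]
The norm of $Q$ is strictly convex. It is $C^1$ away from $0$, with derivative $\re\ip{\cdot}{v(q)}$ at $q$. Hence the norm of $T$ is strictly convex, and $v$ is a homeomorphism between the unit spheres. Since $v(\lambda q)=(\bar\lambda/|\lambda|)v(q)$, it induces a homeomorphism $\hat v:\PP Q\to\PP T$.

For a slice $V\subset T$ with real dual $V^*$, define $\pi:Q\to V^*$ by $\pi(q)=\re\ip{q}{\cdot}|_V$, and put
\[W=\ker\pi,\qquad \Sigma_V=\{q\ne0: v(q)\in V\}.\]

\begin{lem}\label{dual}
The map $\pi:\Sigma_V\to V^*\setminus\{0\}$ is a norm-preserving homeomorphism.
\end{lem}
\begin{proof}
The dual norm on $V^*$ is the quotient norm. By strict convexity each fiber of $\pi$ has a unique element of least norm, and this element varies continuously. A nonzero $q$ has least norm in its fiber exactly when $\re\ip{W}{v(q)}=0$, that is, when $v(q)\in V$.
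\end{proof}

\subsection*{Families and periods}
For $q\ne0$, let $\hat X\to X$ be the double cover, possibly disconnected, on which $q=\omega^2$ for a holomorphic one-form $\omega$. Let $Z\subset\hat X$ be the preimage of $D$ and of the zeros of $q$. It meets every component, since $4g-4+n>0$. Taking the anti-invariant part of complex cohomology under the deck involution, put
\[H=H^1(\hat X)^-,\qquad \Hr=H^1(\hat X,Z)^-,\qquad \Ho=H^1(\hat X\setminus Z)^-.\]
There is an exact sequence of mixed Hodge structures
\[0\to K\to \Hr\to H\to0,\]
with $K$ of type $(0,0)$. The space $F^1\Hr$ consists of the relative classes of holomorphic forms, and maps isomorphically to $H^{1,0}$.

Representing relative classes by compactly supported forms on $\hat X\setminus Z$, we have a perfect pairing
\[(\beta,\gamma)=\frac i4\int_{\hat X}\beta\wedge\gamma,\qquad \beta\in\Ho,\ \gamma\in\Hr.\]
Pairing with $K$ records the residues of $\beta$. On $H$, the Hermitian form $(\alpha,\bar\beta)$ is positive on $H^{1,0}$ and negative on its orthogonal complement $H^{0,1}$.

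By a \emph{family} we mean a smooth irreducible quasi-projective variety $Y$ with a morphism $y\mapsto q_y\in Q\setminus\{0\}$, of injective derivative, such that:
\begin{itemize}
\item the marked points and the zeros of $q_y$ are given by morphisms $x_j:Y\to X$ with disjoint graphs, and $q_y$ has constant order $m_j\ge-1$ at $x_j(y)$;
\item the points of $Z_y$ are given by sections of the resulting smooth family $\mathcal X\to Y$ of double covers;
\item the monodromy is trivial on $H^1(\hat X_y,\mathbb Z/3)$, and has connected Zariski closure on $\Hr$.
\end{itemize}
Every irreducible subvariety of $Q\setminus\{0\}$ has a dense Zariski open subset with a finite \'etale cover that is a family. Over a family, $H$, $\Hr$ and $\Ho$ are local systems, and $K$ is a trivial one. We regard $T_yY$ as a subspace of $Q$.

The first formula below is standard; compare~\cite{KW}.

\begin{lem}\label{periods}
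Let $y$ be a point of a family $Y$, and write $q=q_y=\omega^2$.
\begin{enumerate}
\item For $\varphi\in Q$ we have $\ip{\varphi}{v(q)}=(\varphi/\omega,\bar\omega)$. In particular, $v$ is real-analytic on $Y$.
\item If $\psi\in T_yY$, then $\psi/\omega$ is holomorphic, so $(\psi/\omega,K)=0$.
\item No nonzero element of $K$ pairs to zero with every $\varphi/\omega$.
\item If $\psi\in T_yY\setminus\R q$, then $\re\ip{\psi}{dv(\psi)}>0$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) We have $\ip{\varphi}{v(q)}=\frac i4\int(\varphi/\omega)\wedge\bar\omega$. Near each point of $Z$, let $A$ be the primitive of $\omega$ vanishing there. The relative class of $\bar\omega$ is represented by $\bar\omega-d(\chi\bar A)$, for a cutoff function $\chi$. Since $A\varphi/\omega$ is bounded, Stokes' theorem shows that the correction contributes nothing.

(2) At a marked point, $\psi$ has order at least $m_j$. At any other $x_j$ we have $m_j\ge1$, and $\psi$ has order at least $m_j-1$. In both cases $\psi/\omega$ is holomorphic on $\hat X$.

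(3) If $\beta$ is an anti-invariant meromorphic form with at most simple poles, all in $Z$, then $\omega\beta$ descends to an element of $Q$. Such forms realize the residues of all classes in $\Ho$.

(4) For a real path $q_t$ in $Y$ with $q_0=q$ and velocity $\psi$,
\[\re\ip{q_t-q}{v(q_t)-v(q)}=\int_X(|q_t|+|q|)\bigl(1-\cos\arg(q_t/q)\bigr).\]
Divide by $t^2$. Fatou's lemma gives $\re\ip{\psi}{dv(\psi)}\ge\int(\im\psi/q)^2|q|>0$.
\end{proof}

\subsection*{Hodge theory}
Let $\mathbb V$ be an admissible, graded-polarizable variation of integral mixed Hodge structure on a smooth connected quasi-projective variety $S$. The local systems above are examples. The associated flat bundle has a canonical algebraic structure, in which flat subbundles are algebraic. In our examples it is the structure given by algebraic de Rham cohomology~\cite{D1}. Let $G$ be the identity component of the Zariski closure of the monodromy group.

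\begin{thm}[Deligne, Steenbrink--Zucker, Andr\'e; \cite{D2,SZ,And}]\label{hodge}\leavevmode
\begin{enumerate}
\item The global flat sections of $\mathbb V$ carry a mixed Hodge structure for which evaluation at any point is a morphism.
\item If $\mathbb V$ is pure, then $G$ is semisimple.
\item At a very general $s\in S$, the group $G$ is normal in the Mumford--Tate group. In particular, its Lie algebra is a mixed Hodge substructure of $\End\mathbb V_s$.
\end{enumerate}
\end{thm}

Fix $s_0\in S$. The \emph{period torsor} $P\to S$ consists of the isomorphisms $\mathbb V_s\to\mathbb V_{s_0}$ given by parallel transport followed by an element of the Zariski closure of the monodromy group. It is an algebraic subvariety of the bundle of all isomorphisms~\cite{BT}. Near the identity of $\mathbb V_{s_0}$, a flat trivialization identifies it analytically with $S\times G(\C)$. If $\sigma$ is an algebraic section of $\mathbb V$ or its dual, then $(s,h)\mapsto h\sigma(s)$ is a regular map on $P$.

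We use the Ax--Schanuel theorem in the following form.

\begin{thm}[{\cite[Theorem 1.3]{BT}; see also \cite[Theorem A]{BCFN}}]\label{AS}
Let $A$ be a germ of complex submanifold of $S$ at $s_0$ that is Zariski dense in $S$. Then the Zariski closure of $A\times\{1\}$ in $P$ has dimension at least $\dim A+\dim G$.
\end{thm}

\section{Transcendence of the norm}

Call a family \emph{unitary} if the section $\omega$ of $\Hr$ takes values in a flat subbundle $U$ contained in $F^1\Hr$. The goal of this section is:

\begin{thm}\label{unitary}
If $V\neq 0$ is a semialgebraic slice, then some nonempty open subset of $\Sigma_V$ lies in the image of a unitary family.
\end{thm}

\subsection*{Outline of the proof}
The set $\Sigma_V$ is cut out by equations in periods, and semialgebraicity imposes one equation too many. Theorem~\ref{AS} then forces the norm to be stationary under the monodromy group of a complexified family. Hodge theory supplies an element of its Lie algebra along which the derivative of the norm is a sum of terms of one sign. A similar argument handles the relative periods.

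\subsection*{Proof of Theorem~\ref{unitary}}
Put $k=\dim_\R V$.

\medskip\noindent\textbf{Step 1.} \emph{Complexification.}
The dual norm on $V^*$ is semialgebraic. So there are a real polynomial $\mathcal P(a,r)$ and a nonempty open set $O\subset V^*\setminus\{0\}$ with
\[\mathcal P(a,\|a\|)=0,\qquad\partial_r\mathcal P(a,\|a\|)\ne0\qquad(a\in O).\]
Among the nonempty open subsets of $\Sigma_V\cap\pi^{-1}(O)$, choose one, $M$, whose Zariski closure in $Q$ is minimal. All its nonempty open subsets have the same closure, which is therefore irreducible. Let $Y$ be a family covering a Zariski open subset of that closure. Shrink $M$ and lift it to $Y$, where it is Zariski dense.

Now $M$ is open in the real-analytic set $\{y:v(q_y)\in V\}$. By Lemma~\ref{dual} and Sard's theorem, we may shrink it to a connected real-analytic $k$-manifold on which $\pi$ is a local diffeomorphism. In particular,
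\begin{equation}\label{span}
Q=W+T_yY\qquad(y\in M).
\end{equation}

Let $\bar Y$ be the conjugate variety, and view $Y$ as the totally real diagonal in $Y\times\bar Y$. Let $R$ be the smooth locus of the Zariski closure of $M$ in $Y\times\bar Y$. It is irreducible and is preserved by the exchange of factors. Shrinking again, assume $M\subset R$. At each point, the complexification of $M$ is a $k$-dimensional germ that is Zariski dense in $R$.

The conjugate curves form an algebraic family over $\bar Y$. Its cohomology is the same local system $\Hr$, with the conjugate Hodge filtration. Let $\mathbb V$ be the direct sum of the pull-backs of these two variations to $R$.

Fix any $y\in M$ as base point and write $q=q_y=\omega^2$. Let $G$ and $P$ be the group and torsor of $\mathbb V$, and let
\[\fh\subset\End\Hr_y\oplus\End\Hr_y\]
be the Lie algebra of $G(\R)$. The projections $R\to Y$ and $R\to\bar Y$ are dominant, so the images of $\pi_1(R)$ have finite index. Hence both projections of $\fh$ equal the monodromy Lie algebra $\fg^{\mathrm{rel}}$ of $\Hr$ over $Y$.

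Write $\fh_0$ for the image of $\fh$ in $(\End H_y)^2$, and $\fn\subset\Hom(H_y,K)^2$ for the kernel. By Theorem~\ref{hodge}(2), $\fh_0$ is semisimple.

\medskip\noindent\textbf{Step 2.} \emph{The norm is stationary.} We claim that
\begin{align}
(\omega,(\xi_2-\xi_1)\bar\omega)&=0&&\text{for }(\xi_1,\xi_2)\in\fh_\C,\label{first}\\
(\xi_2-\xi_1)\bar\omega&=0&&\text{for }(\xi_1,\xi_2)\in\fn_\C.\label{second}
\end{align}

Write points of $P$ near $(y,1)$ as $(y_1,y_2,h_1,h_2)$. For $\varphi\in Q$, the functions
\[w_\varphi=\bigl(h_1(\varphi/\omega_{y_1}),\,h_2\bar\omega_{y_2}\bigr),\qquad
w'_\varphi=-\bigl(h_2\overline{(\varphi/\omega_{y_2})},\,h_1\omega_{y_1}\bigr)\]
are regular on $P$, and so is $r=(h_1\omega_{y_1},h_2\bar\omega_{y_2})$. The real-linear map $\pi$ extends to a morphism $Y\times\bar Y\to V^*_\C$. By Lemmas~\ref{dual} and~\ref{periods}(1), the equations
\begin{equation}\label{eqs}
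w_\varphi+w'_\varphi=0\quad(\varphi\in W),\qquad\mathcal P(\pi,r)=0
\end{equation}
hold on $M\times\{1\}$, and therefore on its Zariski closure $\mathcal W\subset P$. Theorem~\ref{AS} gives
\begin{equation}\label{dim}
\dim\mathcal W\ge k+\dim G.
\end{equation}

The map $c(y_1,y_2,h_1,h_2)=(y_2,y_1,\bar h_2,\bar h_1)$ is an antiholomorphic involution near $(y,1)$, and $w'_\varphi=\overline{w_\varphi\circ c}$. Call a tangent vector at $(y,1)$ \emph{real} if $c$ fixes it. A real vector is a pair $(\psi,\xi)$, with $\psi\in T_yY$, $\xi\in\fh_\C$ and $\xi_2=\bar\xi_1$. Along it,
\begin{align}
\tfrac12d(w_\varphi+w'_\varphi)&=\re\ip{\varphi}{dv(\psi)}+\re(\varphi/\omega,(\xi_2-\xi_1)\bar\omega),\label{dw}\\
dr&=\re\ip{\psi}{v(q)}+(\omega,(\xi_2-\xi_1)\bar\omega).\label{dr}
\end{align}

Let $L$ be the common kernel of the forms $d(w_\varphi+w'_\varphi)$, $\varphi\in W$, at $(y,1)$. It is $c$-invariant. Consider
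\[\Lambda=(d\pi,dh):L\to V^*_\C\oplus\fh_\C,\]
which respects the real structures. A real vector in its kernel has the form $(\psi,0)$ with $\psi\in W$. Taking $\varphi=\psi$ in~\eqref{dw} and using Lemma~\ref{periods}(4), we get $\psi\in W\cap\R q=0$. Thus $\Lambda$ is injective.

The space $L$ contains the Zariski tangent space of the irreducible variety $\mathcal W$. By~\eqref{dim} the two coincide, and $\Lambda$ is bijective. Consequently, for each $c$-invariant $\xi\in\fh_\C$ there is $\psi\in W\cap T_yY$ such that $(\psi,\xi)$ is tangent to $\mathcal W$.

Along this vector $d\pi=0$, so the last equation in~\eqref{eqs} gives $dr=0$. Since $\re\ip{W}{v(q)}=0$, formula~\eqref{dr} yields~\eqref{first}.

Suppose in addition that $\xi\in\fn_\C$, so that $\kappa=(\xi_2-\xi_1)\bar\omega$ lies in $K$. Take $\varphi=\psi$ in~\eqref{dw}. The last term vanishes by Lemma~\ref{periods}(2), so again $\psi=0$. Hence $\re(\varphi/\omega,\kappa)=0$ for $\varphi\in W$. This also holds for $\varphi\in T_yY$, and so for all $\varphi\in Q$ by~\eqref{span}. Lemma~\ref{periods}(3) gives $\kappa=0$.

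The $c$-invariant elements span $\fh_\C$ and $\fn_\C$ over $\C$, so the claim follows.

\medskip\noindent\textbf{Step 3.} \emph{Positivity.}
Let $J$ act on $H_y$ by $i$ on $H^{1,0}$ and by $-i$ on $H^{0,1}$. The corresponding operator on the weight one part of $\mathbb V$ at $y$ is $(J,-J)$. By Theorem~\ref{hodge}(3), the flat subspaces $\fh_0$ and $\fn$ are Hodge substructures at very general points of $R$, and by continuity at all points. Thus $(J,-J)$ normalizes $\fh_0$, and $\fn$ is stable under $(\xi_1,\xi_2)\mapsto(\xi_1J,-\xi_2J)$.

Since $\fh_0$ is semisimple, it contains an element $(j_1,j_2)$ inducing the same derivation as $(J,-J)$. Both projections of $\fh_0$ equal the monodromy Lie algebra $\fg$ of $H$ over $Y$, whose center is trivial. Hence $j_1=-j_2=:j$, and $J-j$ commutes with $\fg$. Applying~\eqref{first} to a lift of $(j,-j)$, we obtain
\begin{equation}\label{jzero}
(\omega,\overline{j\omega})=0.
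\end{equation}

The algebra $\fg+\R J$ is stable under the adjoint $\xi\mapsto-J\xi J^{-1}$ for the Hodge inner product. So $H_y$ is an orthogonal sum of irreducible modules $E_\nu$ for this algebra. Put $a_\nu=\dim E_\nu^{1,0}$ and $b_\nu=\dim E_\nu^{0,1}$. On $E_\nu$ the operator $J-j$ is scalar, by Schur's lemma, and $j$ has trace zero. It follows that $j$ acts on $E_\nu^{1,0}$ by $2ib_\nu/(a_\nu+b_\nu)$. Writing $\omega=\sum\omega_\nu$, equation~\eqref{jzero} becomes
\[\sum_\nu\frac{b_\nu}{a_\nu+b_\nu}\,(\omega_\nu,\bar\omega_\nu)=0.\]
Thus $\omega_\nu=0$ whenever $b_\nu>0$. The complex $\fg$-module $E$ generated by $\omega$ therefore lies in $H^{1,0}_y$.

Next apply~\eqref{second} to $(\xi_1,\xi_2)\in\fn$ and to $(\xi_1J,-\xi_2J)$. We get $(\xi_2\pm\xi_1)\bar\omega=0$, and so $\xi_1\omega=0$, as $\xi_1$ is real. The first projection $\fn_1$ of $\fn$ is an ideal of $\fg^{\mathrm{rel}}$, so it annihilates all of $E$. Hence $\fg^{\mathrm{rel}}$ acts on the preimage of $E$ in $\Hr_y$ through $\fg^{\mathrm{rel}}/\fn_1$. This algebra is a quotient of $\fh_0$, so it is semisimple. We conclude that $E$ lifts equivariantly to $\Hr_y$.

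\medskip\noindent\textbf{Step 4.} \emph{The flat subbundle.}
The monodromy over $Y$ has connected Zariski closure, so $E$ extends to a flat subbundle of $H$. The flat Hermitian form is positive on it. Let $e\in H^0(Y,\End H)$ be the orthogonal projection onto $E$. It preserves the Hodge filtration at $y$. By Theorem~\ref{hodge}(1) and strictness, it lies in $F^0$, and preserves $H^{1,0}$ everywhere. Being self-adjoint, it also preserves $H^{0,1}$. Positivity now gives $E\subset H^{1,0}$ at every point of $Y$.

By Step 3, $e$ is in the image of the morphism of mixed Hodge structures
\[H^0(Y,\Hom(H,\Hr))\to H^0(Y,\End H).\]
By strictness it has a lift $\tilde e$ in $F^0$. Then $\tilde e(E)$ is a flat subbundle of $F^1\Hr$. At $y$ it contains the relative class of $\omega$, because $F^1\Hr\to H^{1,0}$ is an isomorphism.

Let $U$ be the sum of all flat subbundles of $\Hr$ contained in $F^1\Hr$. We have shown that $\omega_y\in U_y$ for every $y\in M$. This is an algebraic condition on $y$, and $M$ is Zariski dense in $Y$. So $Y$ is unitary.\qed

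\section{Unitary families and two-forms}\label{sec:forms}

We now show that unitary families are small.

\begin{thm}\label{curve}
The image of a unitary family in $\PP Q$ has dimension at most one. If $g=0$, it is a point.
\end{thm}

\subsection*{Outline of the proof}
Flat sections of $U$ give closed one-forms on $\mathcal X$. Their wedge products descend to $X\times Y$ and restrict to zero on the divisor of $q$. Over a two-dimensional base, the positivity of this divisor forces the products to vanish. In that case the zeros of $q$ cannot move.

\subsection*{The two-forms}
Let $Y$ be unitary. The form $(\alpha,\bar\beta)$ is a flat positive metric on $U$. A flat section $\alpha$ of $U$ over a small ball $B\subset Y$ is a family of holomorphic forms $\alpha_y$ whose absolute and relative periods are constant. Put
\[\Phi_\alpha(x)=\int_{p(y)}^x\alpha_y\qquad(x\in\hat X_y),\]
where $p(y)\in Z_y$ is a section lying in the component of $x$. Changing the path or the section $p$ changes $\Phi_\alpha$ by a constant. So $\tilde\alpha=d\Phi_\alpha$ is a well-defined closed holomorphic one-form on $\mathcal X|_B$. It is anti-invariant, and $p^*\tilde\alpha=0$ for every section $p$ of $Z$.

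For flat sections $\alpha,\beta$, the invariant form $\tilde\alpha\wedge\tilde\beta$ descends to a closed holomorphic two-form $\Omega_{\alpha\beta}$ on $X\times B$. It restricts to zero on the graph of each $x_j$.

\begin{lem}\label{still}
Let $S\subset Y$ be a smooth connected subvariety. If all the forms $\Omega_{\alpha\beta}$ restrict to zero on $X\times S$, then $S\to\PP Q$ is constant.
\end{lem}
\begin{proof}
Fix $s\in S$ and $\eta\in T_sS$. Let $h_\alpha=\partial_\eta\Phi_\alpha$, the derivative being taken with the point of $X$ held fixed. This is a holomorphic function on $\hat X_s\setminus Z_s$. The hypothesis gives
\begin{equation}\label{wedge}
h_\alpha\beta_s=h_\beta\alpha_s.
\end{equation}

Write $\omega=\sum c_a\alpha_a$ in a flat frame, and take $\beta=\sum c_a(s)\alpha_a$, so that $\beta_s=\omega_s$. Near a section $p$ above $x_j$, and in a local coordinate $z$ on $X$,
\[A:=\int_{p(y)}^z\omega_y=(z-x_j(y))^{1+m_j/2}\,u(z,y)\]
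with $u$ holomorphic. Either $m_j\ge1$ or $x_j$ is constant, so $\partial_\eta A\to0$ at $p(s)$. With all primitives based at $p$, we have
\[h_\beta=\partial_\eta A-\sum(\partial_\eta c_a)\Phi_{\alpha_a}.\]
Thus $h_\beta$ tends to zero at every point of $Z_s$, and vanishes by the maximum principle. By~\eqref{wedge}, $h_\alpha=0$ for all $\alpha$.

This holds for all $s$ and $\eta$. So, over a ball in $S$ and for $\alpha\neq0$, the square $\tilde\alpha^2$ is the pull-back of a fixed nonzero meromorphic quadratic differential on $X$. Since $p^*\tilde\alpha=0$ for every $p$, each $x_j$ is constant. Hence the divisor of $q_s$ is constant.
\end{proof}

\subsection*{Proof of Theorem~\ref{curve}}
If $g=0$, every holomorphic two-form on the product of $X$ with a disk is zero. So Lemma~\ref{still} applies to every smooth curve in $Y$, and the image of $Y$ is a point.

In general, suppose that the image has dimension at least two. Choose a smooth irreducible locally closed surface $S\subset Y$ that is generically finite over its image in $\PP Q$. Let $\widetilde S$ be a smooth projective compactification, with normal crossing boundary, on which this map extends to a morphism $\phi:\widetilde S\to\PP Q$.

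\medskip\noindent\textbf{Step 1.} \emph{The forms extend.}
The monodromy around a boundary component is quasi-unipotent and trivial modulo $3$, hence unipotent. On $U$ it is also unitary, hence trivial. So $U$ extends to a unitary local system on $\widetilde S$. We show that, for local flat sections $\alpha,\beta$, the form $\Omega_{\alpha\beta}$ extends holomorphically across the boundary.

Choose coordinates $(s,t)\in\Delta^2$ at a smooth point of the boundary, which is given by $s=0$. Extension may be checked after replacing $s$ by $s^2$. So assume $q=s^{2l}q^\flat$, with $l\in\mathbb Z$ and $q^\flat:\Delta^2\to Q\setminus\{0\}$ holomorphic. Let $N\subset X$ be a disk whose closure avoids $D$ and the zeros of $q^\flat(0,0)$. After shrinking the bidisk, the double cover is trivial over $N\times\Delta^*\times\Delta$. On either sheet, $\Phi_\alpha$ is holomorphic and well defined up to an additive constant.

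Fix $t$ and a point $x\in N$ on that sheet. After a further base change $s\mapsto s^m$, the curves $\hat X_{s,t}$, marked by $Z$ and $x$, extend to a stable family over $s=0$. For small $s$, the fiber is the union of a part of bounded geometry, containing the marked points, and of collars whose moduli tend to infinity. The forms $\alpha_{s,t}$ have constant $L^2$ norm. They are therefore uniformly bounded on the first part, including the boundary circles of the collars.

The period of $\alpha$ around a collar is constant. Its square is bounded by a constant divided by the modulus, so it is zero. Thus $\alpha$ has a holomorphic primitive on each collar. This primitive has bounded oscillation on each boundary circle. Its mean values on the two circles agree, since both equal its constant Laurent coefficient. Hence the integral of $\alpha$ across a collar is bounded.

The monodromy around $s=0$ is a product of twists in the collars. It follows that $\Phi_\alpha(x,s,t)$ is single-valued and bounded as $s\to0$. Its ambiguity was an additive constant, so it was already single-valued before the further base change. Its Laurent series in $s$ thus has no negative terms, for any $(x,t)$.

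So $\Phi_\alpha$ and $\Omega_{\alpha\beta}$ extend to $N\times\Delta^2$. This proves the extension of $\Omega_{\alpha\beta}$ outside a subset of codimension two in $X\times\widetilde S$, and Hartogs' theorem gives the rest.

\medskip\noindent\textbf{Step 2.} \emph{The forms vanish.}
In a flat orthonormal frame $(\alpha_a)$, set
\[\Xi=\sum_{a,b}\Omega_{\alpha_a\alpha_b}\wedge\overline{\Omega_{\alpha_a\alpha_b}}.\]
This does not depend on the frame. It is a smooth closed $(2,2)$-form on the threefold $X\times\widetilde S$.

Let $\mathcal D$ be the zero divisor of the tautological section of $K_X^2(D)\boxtimes\phi^*\mathcal O(1)$. It contains no curve $X\times\{s\}$, so each of its components is the closure of the graph of some $x_j$. Therefore $\int_{\mathcal D}\Xi=0$.

The class of $\mathcal D$ is represented by $\theta=\theta_X+\phi^*\theta_{\mathrm{FS}}$, where $\theta_X$ is an area form of mass $4g-4+n>0$ and $\theta_{\mathrm{FS}}$ is the Fubini--Study form. Hence
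\[\int_{X\times\widetilde S}\Xi\wedge\theta=0.\]
The form $\theta$ is semipositive, and is positive on a dense open set. So the integrand is nonnegative, and on that set it vanishes only where all the $\Omega_{\alpha_a\alpha_b}$ do. These forms are therefore zero, contrary to Lemma~\ref{still}.\qed

\section{Teichm\"uller slices vs symmetric slices}\label{sec:slices}

It remains to prove Theorems~\ref{semi} and~\ref{main}.

\subsection*{Outline of the proofs}
By the last two sections, an open piece of a semialgebraic slice is dual to part of the cone over a curve in $\PP Q$. In dimension at least three, this curve is a line. The maximum principle finds a point on the line where the norm of $Q$ has infinite second derivative, and duality turns it into a flat point of the slice. A strictly convex operator norm has no such point.

\subsection*{Proof of Theorem~\ref{semi}}
Let $Y$ be given by Theorem~\ref{unitary}, and let $C\subset\PP Q$ be the closure of its image. Some open subset of $V$ projects into $\hat v(C)\subset\PP T$. If $g=0$, then $C$ is a point by Theorem~\ref{curve}, so $V$ lies in a complex line. This proves (2).

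Now let $k=\dim_\R V\ge3$ and $V'=V+iV$. By Theorem~\ref{curve}, $C$ is an irreducible curve. Since $\Sigma_V$ has dimension $k$, the variety $Y$ is a surface dominating the cone over $C$.

\medskip\noindent\textbf{Step 1.} \emph{The curve is a line.}
The generic rank of $V\setminus\{0\}\to\PP T$ is $k-2$ if $V$ is complex, and $k-1$ otherwise. It is at most two, because $\hat v(C)$ is homeomorphic to $C$. So either $V$ is a complex plane or $k=3$, and in both cases the rank is two.

If $\dim_\C V'=2$, put $\Gamma=\PP V'$. Otherwise $V$ is totally real of dimension three, and we let $\Gamma\cong\R\PP^2$ be its image in $\PP T$. In either case $\Gamma$ is a closed real-analytic surface. By invariance of domain, $\hat v^{-1}(\Gamma)$ contains a nonempty open subset of $C$. Since $v$ is real-analytic on the connected manifold $Y$, and $\hat v$ is continuous, we get $\hat v(C)\subset\Gamma$.

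The normalization of $C$ now maps to $\Gamma$ by a continuous map that is locally injective, and injective outside a finite set. Such a map of closed connected surfaces is a homeomorphism. Thus $\Gamma$ is orientable, which excludes $\R\PP^2$. So $\dim_\C V'=2$ and $\hat v(C)=\PP V'$.

This means that $\Sigma_{V'}$ is the punctured cone over $C$. By Lemma~\ref{dual}, the linear projection to $\PP(V'^*)$ has center disjoint from $C$, and maps $C$ bijectively onto this line. Hence $C$ has degree one. We conclude that $Q'=\Sigma_{V'}\cup\{0\}$ is a complex plane, and that $V'$ is its dual as a normed space.

\medskip\noindent\textbf{Step 2.} \emph{A divergent integral.}
Choose a basis $q_1,q_2$ of $Q'$ with $q_2$ in the image of $Y$, and put
\[I(t)=\int_X\frac{|q_1|^2}{|q_2+tq_1|},\qquad t\in\C.\]
We claim that $I(t_0)=\infty$ for some $t_0$.

Outside a finite set of values of $t$, the differentials $q_2+tq_1=\omega_t^2$ lift locally to $Y$. Write $\omega_t=\sum c_a(t)\alpha_a$ in a flat orthonormal frame of $U$. The derivative of the absolute class of $\omega_t$ is the class of the holomorphic form $q_1/2\omega_t$. Therefore $I=4\sum|c_a'|^2$, and $I$ is subharmonic outside a finite set.

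Let $\rho(w)\,dA$ be the push-forward of the measure $|q_1|$ under $w=-q_2/q_1$. Then
\[I(t)=\int_\C\frac{\rho(w)}{|w-t|}\,dA.\]
The density $\rho$ is integrable, and is bounded outside any neighborhood of a certain finite subset of $\C$. Near each $w_0\in\C$ it is comparable to a power $|w-w_0|^{-\gamma}$.

If $I$ were finite everywhere, every such $\gamma$ would be less than $1$. Then $\rho\in L^1\cap L^p$ for some $p>2$, so $I$ would be continuous and would tend to zero at infinity. Finite sets are removable for bounded subharmonic functions, so the maximum principle would give $I\le0$. This is absurd, and the claim follows.

\medskip\noindent\textbf{Step 3.} \emph{A flat point.}
Let $q_0$ be $q_2+t_0q_1$, scaled to have norm one, and let $v_0=v(q_0)$. Subtract a multiple of $q_0$ from $q_1$ so that $\ip{q_1}{v_0}=0$. Let $v_0,v_1$ be the basis of $V'$ dual to $q_0,q_1$.

The function $f=q_1/q_0$ satisfies $\int|f|^2|q_0|=\infty$, and the divergence occurs at a pole of $f$. Looking at a sector there, we see that $\int(\im e^{i\theta}f)^2|q_0|=\infty$ for every real $\theta$. Now
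\[\|q_0+tq_1\|-1=\int_X\bigl(|1+tf|-1-\re tf\bigr)|q_0|,\]
and the integrand is nonnegative. If $t\to0$ with $t/|t|\to e^{i\theta}$, the integrand divided by $|t|^2$ tends to $\frac12(\im e^{i\theta}f)^2|q_0|$. Fatou's lemma gives
\begin{equation}\label{sharp}
\frac{\|q_0+tq_1\|-1}{|t|^2}\longrightarrow\infty\qquad\text{as }t\to0\text{ in }\C.
\end{equation}

For small $\tau\in\C$, the functional $v_0+\tau v_1$ attains its norm on the line through some $q_0+tq_1$. Here $t\to0$ as $\tau\to0$, since $\hat v$ is a homeomorphism. Given $\lambda>0$, it follows from~\eqref{sharp} that for all sufficiently small $\tau$,
\[1\le\|v_0+\tau v_1\|=\frac{|1+t\tau|}{\|q_0+tq_1\|}\le\frac{1+|t||\tau|}{1+\lambda|t|^2}\le1+\frac{|\tau|^2}{4\lambda}.\]
So $\|v_0+\tau v_1\|=1+o(|\tau|^2)$. Finally, $V$ has real codimension at most one in $V'$, so it contains unit vectors $u_0\in\C v_0$ and $u_1\in\C v_1$. These have the required property.\qed

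\subsection*{Operator norms}
The following elementary fact expresses the curvature of spectrahedra; compare~\cite{NS}.

\begin{lem}\label{matrix}
Let $A,B$ be matrices whose operator norms satisfy $\|A+\tau B\|=1+o(\tau^2)$ as $\tau\to0$ in $\R$. Then $\|A+\tau B\|=1$ for all small $\tau$.
\end{lem}
\begin{proof}
Replace $A$ by $\left(\begin{smallmatrix}0&A\\A^*&0\end{smallmatrix}\right)$, and likewise $B$. Now both are Hermitian, and $\lambda(\tau)=\|A+\tau B\|$ is the largest eigenvalue of $A+\tau B$. The matrix $P_\tau=\lambda(\tau)-A-\tau B$ is positive semidefinite.

Suppose $Ax=x$. Then $x^*P_\tau x=o(\tau^2)-\tau x^*Bx$ is nonnegative for both signs of $\tau$, so $x^*Bx=0$. Hence
\[|P_\tau x|^2\le\|P_\tau\|\,x^*P_\tau x=o(\tau^2).\]
Since $P_\tau x=-\tau Bx+o(\tau^2)$, we get $Bx=0$.

Thus $A+\tau B$ is the identity on the top eigenspace of $A$, and preserves its orthogonal complement. On that complement its eigenvalues remain below $1$ for small $\tau$.
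\end{proof}

\subsection*{Proof of Theorem~\ref{main}}
Consider the Harish-Chandra realization $\B\subset\mathfrak p^+$ centered at $p$. Hermann's convexity theorem~\cite{Wolf} states that
\[\B=\{z\in\mathfrak p^+:\|\operatorname{ad}(\re z)\|<1\},\]
where the norm is the operator norm on the Lie algebra of $\operatorname{Aut}\B$, with its Cartan inner product. The Kobayashi norm at the center of the unit ball of a complex normed space is the given norm. So every slice of $T_p\B$ is isometric to a real vector space of matrices with the operator norm. In particular, it is semialgebraic.

Suppose $V\subset T$ is isometric to such a slice and $\dim_\R V\ge3$. By Theorem~\ref{semi} and Lemma~\ref{matrix}, the unit sphere of $V$ contains a segment. This contradicts the strict convexity of the Teichm\"uller norm.\qed

\begin{example}
Let $X$ be the torus $y^3=z(z-1)$, marked at the three points above $z=0,1,\infty$. The automorphism $y\mapsto e^{2\pi i/3}y$ splits $Q$ into the eigenspaces
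\[Q'=\{(az+b)\,y^{-5}dz^2:a,b\in\C\}\qquad\text{and}\qquad\C\,y^{-4}dz^2.\]
The projection to $Q'$ is an average of isometries, so it has norm one. Hence the annihilator $V'\subset T_X\T_{1,3}$ of $y^{-4}dz^2$ is isometric to the dual of $Q'$.

By the bilinear relations, $\|(z-t)y^{-5}dz^2\|$ is a constant Hermitian form in the periods of
\[(z-t)^{1/2}z^{-5/6}(z-1)^{-5/6}\,dz.\]
These are the cyclic forms of the quadrilateral $(1,1,1,9)$ studied in~\cite{EMMW}. Their periods satisfy a hypergeometric equation with rational exponents and exponent differences $(\frac23,\frac23,\frac23)$. This triple is equivalent to the tetrahedral entry $(\frac23,\frac13,\frac13)$ of Schwarz's list~\cite{Sch}, so the periods are algebraic functions of $t$. Thus $Q'$ and $V'$ are semialgebraic, and transcendence alone could not have proved Theorem~\ref{main}.
\end{example}

\end{document}
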